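\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HH}{\mathbb H}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}

\baselineskip=15pt

\title{Theta functions and periods in large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We count the vectors of squared length at most $tg/\pi$ in the period lattice of a compact Riemann surface of large genus $g$. If the surfaces converge locally to the hyperbolic plane, with systole bounded below, their number is $e^{tg+o(g)}$ for $t\le 1$, and it is the volume of the ball up to a factor $e^{o(g)}$ for $t\ge 1$. This law characterizes local convergence. The short vectors are found by writing the bidifferential defined by second order theta functions as a Poincar\'e series. As an application, the theta, Hodge and Fuchsian projective structures are shown to be asymptotically equal.
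\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{se1}

Let $X$ be a compact Riemann surface of genus $g\ge2$. With the Hodge norm, $\Lambda=H_1(X,\mathbb Z)$ is a lattice of covolume one in a Euclidean space of dimension $2g$, the \emph{period lattice} of $X$. Let $N_X(r)$ be the number of its vectors of length at most $r$. For principally polarized abelian varieties in general, Siegel's mean value formula says that the average number of nonzero vectors in a ball is the volume of the ball. When $\pi r^2=tg$, this volume is $\exp(g(1+\log t)+o(g))$. So a typical point of $A_g$ has no nonzero period with $t<1/e$. Buser and Sarnak \cite{BS} discovered that Jacobians behave differently: each of them has a nonzero period of squared length $O(\log g)$. Bounds for further successive minima were obtained in \cite{Mu,BPS}. These results concern individual short vectors. To our knowledge, the growth of $N_X(r)$ at the natural scale $r^2\asymp g$ has not been determined for any family of surfaces with large injectivity radius.

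The period lattice also governs two intrinsic bidifferentials on $X$, that is, symmetric sections of $(K_X\boxtimes K_X)(2\Delta)$ on $X\times X$, where $\Delta$ is the diagonal. The first one, $\eta_X$, comes from Hodge theory and describes the second fundamental form of the Torelli map \cite{CFG}. The second one, $\sigma_X$, was constructed by Biswas, Ghigi and Vai \cite{BGV} from the sections of $2\Theta$. They define projective structures $\beta^\eta_X$ and $\beta^\theta_X$, and uniformization defines a third one, $\beta^u_X$. The authors of \cite{BGV} initially expected $\sigma_X=\eta_X$, and disproved this in genus one. It is now known that the three projective structures are pairwise different on $M_g$ for every $g\ge 2$ \cite{BCFP,BV}.

The purpose of this paper is to use $\sigma_X$ to count the periods. Consider a sequence of surfaces whose systoles are bounded below and which converges to the hyperbolic plane in the sense of Benjamini and Schramm. Our main result (Theorem \ref{main}) is that
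\begin{equation}\label{law}
\lim_{g\to\infty}\ \frac1g\,\log N_X\Bigl(\sqrt{tg/\pi}\Bigr)\ =\ h(t)\ :=\
\begin{cases} t & \text{if } 0<t\le 1,\\ 1+\log t & \text{if } t\ge 1.\end{cases}
\end{equation}
Thus these Jacobians have exponentially more vectors than a typical abelian variety throughout the range $0<t<1$, and the excess disappears exactly at $t=1$. No spectral gap is assumed. Conversely, for surfaces with systole bounded below, \eqref{law} implies convergence to the hyperbolic plane. The law holds for every sequence whose systole tends to infinity, and for Weil--Petersson random surfaces (Corollary \ref{random}).

Section \ref{se2} fixes the notation. In Section \ref{se3} we show that $\sigma_X$ is a Poincar\'e series, over the homology cover of $X$, of a kernel $T$ which agrees with $\eta_X$ along $3\Delta$. The kernel has one pole for each period $\lambda$, with leading coefficient $e^{-\pi|\lambda|^2}$. In Section \ref{se4} we apply the residue theorem to the poles lying in a ball. This yields an explicit lower bound for $N_X(r)$ which requires no convergence hypothesis, and involves only the systole and the diameter of $X$ (Theorem \ref{lower}). The idea was suggested by the $SU(2)$ symmetry of the free boson at the self-dual radius (see \cite{DVV}), where $T$ occurs in the two point function of the charged currents. No physics is used in the proofs.

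The upper bound comes from an estimate for Riemann's theta function: on these Jacobians the maximum of $\|\theta\|$ exceeds its mean only by a factor $e^{o(g)}$ (Theorem \ref{flat}). By Quillen's theorem, $\|\theta\|^2$ is proportional to the determinant of a twisted Dirac Laplacian. Large genus asymptotics for determinants of Laplacians were obtained in \cite{Na,JSS}, under hypotheses on the small eigenvalues, and for the Dirac spectrum in \cite{MS}. In our situation the determinant vanishes along the theta divisor, so there is no gap. We control the small eigenvalues on average over the Jacobian by means of Fay's determinant identity. This occupies Section \ref{se5}. The two bounds are combined in Section \ref{se6}.

In Section \ref{se7} we return to projective structures. Along the same sequences, the mean distance between any two of $\beta^\theta_X$, $\beta^\eta_X$ and $\beta^u_X$ tends to zero (Theorem \ref{final}). In this sense the expectation of \cite{BGV} is correct in the limit of large genus.

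Two questions are left open. We do not know whether the lower bound in \eqref{law} holds for \emph{every} sequence of curves; our argument needs the diameter to be $o(g)$. It would also be interesting to know whether the error term $o(g)$ can be replaced by $O(\log g)$ for random or arithmetic surfaces.

\section{The period lattice}\label{se2}

Equip $X$ with its hyperbolic metric. The distance is denoted by $d$, the injectivity radius by $\inj$, and the area measure, of total mass $4\pi(g-1)$, by $\nu$. The pointwise norm of a differential is the modulus of its value on a unit tangent vector.

Choose a symplectic basis $\{a_j,b_j\}$ of $H_1(X,\mathbb Z)$. Let $\omega=(\omega_1,\dots,\omega_g)$ be the vector of normalized holomorphic $1$-forms, $\tau$ the period matrix, and $Y=\Im\tau$. Set
$$
\Lambda=\mathbb Z^g+\tau\mathbb Z^g,\qquad J=\mathbb C^g/\Lambda,\qquad
H(z,w)=z^tY^{-1}\overline w,\qquad Q(z)=z^tY^{-1}z,
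$$
and $|z|^2=H(z,z)$. The torus $J$ has volume one. For $w\in\mathbb C^g$ put $\omega_w:=H(\omega,w)\in H^0(X,K_X)$, and let $\xi_y\in\mathbb C^g$ be the value of $\omega$ on a unit tangent vector at $y$. The bilinear relations give
\begin{equation}\label{bil}
\int_X|\omega_w|^2d\nu=\int_X|H(\xi_y,w)|^2d\nu(y)=|w|^2,\qquad \int_X|\xi_y|^2d\nu(y)=g .
\end{equation}
On $\Lambda=H_1(X,\mathbb Z)$ the form $\Im H$ is the intersection pairing, up to sign. Hence $\pm\Im\omega_\lambda$ is the harmonic form Poincar\'e dual to $\lambda$, and $|\lambda|^2$ is the least energy of a closed form in its class.

For $s>0$ define
$$
Z_X(s):=\sum_{\lambda\in\Lambda}e^{-\pi s|\lambda|^2}\ \ge\ 1 .
$$
The dual lattice of $\Lambda$ is $i\Lambda$. Poisson summation, followed by differentiation at $s=1$, gives
\begin{equation}\label{poisson}
Z_X(s)=s^{-g}Z_X(1/s),\qquad \sum_{\lambda\in\Lambda}(g-2\pi|\lambda|^2)\,e^{-\pi|\lambda|^2}=0 .
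\end{equation}

Let $\theta(z)=\sum_{n\in\mathbb Z^g}\exp(\pi i\,n^t\tau n+2\pi i\,n^tz)$, with divisor $\Theta\subset J$. For $w=\tau a+b$, with $a,b\in\mathbb R^g$, put $\theta[w](z)=\exp(\pi i\,a^t\tau a+2\pi i\,a^t(z+b))\,\theta(z+w)$. The function
$$
\|\theta\|(z):=|\theta(z)|\,e^{-\pi Q(\Im z)}
$$
descends to $J$, and
\begin{equation}\label{char}
|\theta[w](z)|\,e^{-\pi Q(\Im z)}=\|\theta\|(z+w).
\end{equation}

\begin{lemma}\label{parseval}
The following holds:
$$Z_X(1)=\int_J\|\theta\|^4\ \Big/\ \Bigl(\int_J\|\theta\|^2\Bigr)^2 .$$
\end{lemma}

\begin{proof}
We have $\|\theta\|^2(\tau a+b)=|\sum_n\exp(\pi i(n+a)^t\tau(n+a)+2\pi i\,n^tb)|^2$. Take $l,m\in\mathbb Z^g$ and set $\lambda=\tau m-l$. Integrating first in $b$, and then unfolding the integral in $a$, we find that the Fourier coefficient of this function at $e^{2\pi i(l^ta+m^tb)}$ is
$$
e^{\pi i\,m^t\tau m}\int_{\mathbb R^g}e^{-2\pi a^tYa+2\pi i\,a^t\lambda}\,da
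=\det(2Y)^{-1/2}\,e^{\pi i\,m^t\tau m-\pi Q(\lambda)/2}.
$$
Since $m^tYm=Q(\Im\lambda)$, its modulus is $\det(2Y)^{-1/2}e^{-\pi|\lambda|^2/2}$. Now apply Parseval's identity.
\end{proof}

\begin{definition}
Fix $0<\rho\le1$. The surface $X$ is \emph{$\rho$-thick} if $\inj\ge\rho$ everywhere. A sequence of $\rho$-thick surfaces with $g\to\infty$ \emph{converges to $\HH$} if $\nu\{\inj<R\}=o(g)$ for every $R>0$.
\end{definition}

This is Benjamini--Schramm convergence to the hyperbolic plane \cite{7s}. The index of the sequence will be omitted. From now on $C$ denotes a positive constant which depends only on $\rho$ and may change from line to line; any further dependence is indicated. Let $n_X(L)$ be the number of oriented closed geodesics of length at most $L$, iterates included. The next lemma is standard.

\begin{lemma}\label{geom}\mbox{}
\begin{enumerate}
\item If $X$ is $\rho$-thick, a disc of radius $R$ meets at most $Ce^{L+2R}$ closed geodesics of length at most $L$. Moreover $n_X(L)\le Cge^L$ and $\diam X\le Cg$.
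\item A sequence of $\rho$-thick surfaces with $g\to\infty$ converges to $\HH$ if and only if $n_X(L)=o(g)$ for every $L$. In this case $\diam X=o(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The lifts of a point to $\HH$ are $2\rho$-separated, so there are at most $Ce^L$ geodesic loops of length at most $L$ at each point. A closed geodesic of length $L$ meeting the disc $D(x,R)$ is freely homotopic to a loop at $x$ of length at most $L+2R$. Since $X$ is covered by $Cg$ discs of radius $1$, (1) follows.

A geodesic loop of length $\ell'$ is based at distance $\delta$ from the axis of its class, of translation length $\ell\ge2\rho$, where $\sinh(\ell'/2)=\cosh\delta\,\sinh(\ell/2)$. So every point of $\{\inj<R\}$ is within distance $C(R)$ of a closed geodesic shorter than $2R$, and $\nu\{\inj<R\}\le C(R)\,n_X(2R)$. Conversely, a disc of radius $\rho$ centered on a closed geodesic of length at most $L$ lies in $\{\inj\le L/2+\rho\}$. Choose one such disc for each geodesic. By (1) these discs have multiplicity at most $C(L)$. This proves the equivalence.

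Finally, fix $R\ge1$ and mark points at intervals $2R$ along a minimizing segment of length $\diam X$. The discs of radius $R$ around them are disjoint. At most $Cge^{-R}$ of the points have $\inj\ge R$. Each of the others is the center of a disc of radius $\rho$ contained in $\{\inj<R+\rho\}$, so there are $o(g)$ of them. Thus $\limsup\,(\diam X)/g\le CRe^{-R}$ for every $R\ge 1$.
\end{proof}

\section{The section $\sigma_X$ as a Poincar\'e series}\label{se3}

Let $\widehat X\to X$ be the Galois cover with group $\Lambda$, whose action is written $x\mapsto x+\lambda$. Let $A:\widehat X\to\mathbb C^g$ be a primitive of $\omega$. For $x,y\in\widehat X$ write $z=A(x)-A(y)$. Let $E$ be the prime form \cite[Chapter II]{Fay}. If $\zeta$ is a regular odd characteristic, then
$$
E(x,y)^2=\frac{\theta[\zeta](z)^2}{\alpha(x)\,\alpha(y)},\qquad\text{where}\quad
\alpha=\sum_j\frac{\partial\theta[\zeta]}{\partial z_j}(0)\,\omega_j .
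$$
The prime form is antisymmetric, it vanishes only over $\Delta$, and in a local coordinate it is asymptotic to $(u-v)/\sqrt{du\,dv}$. By \eqref{char},
$$
\|E\|(x,y):=|E(x,y)|\,e^{-\pi Q(\Im z)}
$$
is a function on $X\times X$. It is positive off $\Delta$, and $\|E\|/d\to1$ along $\Delta$.

The canonical bidifferential $\Omega=d_xd_y\log E$ has $a_k$-periods $0$ and $b_k$-periods $2\pi i\,\omega_k$. The Hodge theoretic bidifferential is
\begin{equation}\label{eta}
\eta_X(x,y)=\Omega(x,y)-\pi\,\omega(x)^tY^{-1}\omega(y);
\end{equation}
see \cite[Section 6]{BGV}.

\begin{definition}
Set $T(x,y):=e^{-\pi Q(z)}E(x,y)^{-2}$. This is a symmetric meromorphic bidifferential on $\widehat X\times\widehat X$. It has no zeros, and it has double poles along the curves $x=y+\lambda$.
\end{definition}

\begin{lemma}\label{T}\mbox{}
\begin{enumerate}
\item $T(x+\lambda,y)=e^{-2\pi H(z,\lambda)-\pi|\lambda|^2}\,T(x,y)$ for all $\lambda\in\Lambda$.
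\item $|T(x,y)|=e^{-\pi|z|^2}\,\|E\|(x,y)^{-2}$.
\item Near the diagonal $T=((u-v)^{-2}+O(1))\,du\,dv$, and $T-\eta_X$ vanishes on the diagonal.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\lambda=m+\tau n$, the function $\theta[\zeta]^2$ is multiplied by $\exp(-2\pi i\,n^t\tau n-4\pi i\,n^tz)$ under $z\mapsto z+\lambda$. Using $\lambda-\overline\lambda=2iYn$, one sees that $f=e^{\pi Q}\theta[\zeta]^2$ satisfies
\begin{equation}\label{autom}
f(z+\lambda)=e^{2\pi H(z,\lambda)+\pi|\lambda|^2}f(z).
\end{equation}
This gives (1). Statement (2) follows from $\Re Q(z)+2Q(\Im z)=|z|^2$.

The form $F=e^{\pi Q(z)/2}E$ is antisymmetric, so locally $F=(u-v)(1+c(u,v)(u-v)^2)$ with $c$ holomorphic. Both $T=F^{-2}$ and $\partial_u\partial_v\log F$ are of the form $(u-v)^{-2}-2c+O(u-v)$. By \eqref{eta}, the latter is $\eta_X$.
\end{proof}

The sections of $2\Theta$ are the entire functions satisfying \eqref{autom}, with the Hermitian product $\int_Jf_1\overline{f_2}\,e^{-2\pi|z|^2}$. By Lemma \ref{T}, the map $f\mapsto f(z)T(x,y)$ identifies the pullback of $2\Theta$ under the difference map $X\times X\to J$ with $(K_X\boxtimes K_X)(2\Delta)$. By definition \cite[Section 3]{BGV}, $\sigma_X$ is the image of the section which is orthogonal to all those vanishing at $0$, normalized to have biresidue $1$. Put
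$$
p_\lambda:=e^{-\pi|\lambda|^2}/Z_X(1),\qquad q_X:=\sum_{\lambda\in\Lambda}p_\lambda\,\omega_\lambda^2\ \in\ H^0(X,2K_X).
$$

\begin{proposition}\label{poincare}
We have
$$
\sigma_X(x,y)=\frac1{Z_X(1)}\sum_{\lambda\in\Lambda}T(x+\lambda,y),\qquad (\sigma_X-\eta_X)\big\vert_\Delta=2\pi^2q_X .
$$
\end{proposition}

\begin{proof}
The series $k(z)=\sum_\lambda e^{-2\pi H(z,\lambda)-\pi|\lambda|^2}$ satisfies \eqref{autom}, since $\Im H$ is integral on $\Lambda$. For every section $f$, unfolding gives
$$
\int_Jf\,\overline k\,e^{-2\pi|z|^2}=\int_{\mathbb C^g}f\,e^{-2\pi|z|^2}=2^{-g}f(0).
$$
Hence $\sigma_X=k(z)T/k(0)$, and this is the first formula by Lemma \ref{T}(1). The second one follows from Lemma \ref{T}(3) and from
$k(z)/k(0)=1+2\pi^2\sum_\lambda p_\lambda H(z,\lambda)^2+O(|z|^4)$.
\end{proof}

We shall need a bound for the prime form which is uniform in the genus. It is a version of Onsager's electrostatic inequality \cite{On}. For distinct points $x_1,\dots,x_n\in X$ and signs $\epsilon_1,\dots,\epsilon_n$ with $\sum\epsilon_j=0$, set
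\begin{equation}\label{Pi}
\Pi:=\prod_{j<k}\|E\|(x_j,x_k)^{\epsilon_j\epsilon_k},\qquad d_j:=\min\bigl\{1,\ \min_{k\ne j}d(x_j,x_k)\bigr\}.
\end{equation}

\begin{lemma}\label{onsager}
If $X$ is $\rho$-thick, then $\Pi\le C^n\prod_jd_j^{-1/2}$. In particular $\|E\|(x,y)^{-2}\le C$ whenever $d(x,y)\ge\rho$.
\end{lemma}

\begin{proof}
Let $U(x)=\sum_j\epsilon_j\log\|E\|(x,x_j)$. Because $\sum\epsilon_j=0$, the contribution of the metric at $x$ cancels, and $\sum_j\epsilon_jQ(\Im A(x)-\Im A(x_j))$ is an affine function of $\Im A(x)$. So $U$ is harmonic away from the points $x_j$.

The discs $D_j=D(x_j,\rho d_j/3)$ are embedded and have disjoint closures. In the coordinate $u$ of the Poincar\'e disc centered at $x_j$, the disc $D_j$ is $\{|u|<r_j\}$, with $r_j\ge d_j/C$. On it $U=\epsilon_j\log(2|u|)+U_j$, where $U_j$ is harmonic and $U_j(0)=\sum_{k\ne j}\epsilon_k\log\|E\|(x_j,x_k)$. Green's formula gives
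$$
0\le\int_{X\setminus\bigcup D_j}|\nabla U|^2
=-\sum_j\Bigl(2\pi\log(2r_j)+2\pi\epsilon_jU_j(0)+\int_{D_j}|\nabla U_j|^2\Bigr).
$$
Therefore $2\log\Pi=\sum_j\epsilon_jU_j(0)\le-\sum_j\log(2r_j)$.
\end{proof}

\section{Residues and short periods}\label{se4}

We now truncate the series of Proposition \ref{poincare}. The truncated series is no longer invariant under $\Lambda$, and the defect is carried by the periods near the boundary of the region of summation.

\begin{lemma}\label{path}
Let $X$ be $\rho$-thick, and let $c$ be a minimizing geodesic segment in $X$ of length $\ell$. Then $|\int_c\omega|^2\le C\ell$.
\end{lemma}

\begin{proof}
Take $w\in\mathbb C^g$ with $|w|=1$. The mean value inequality gives $|\omega_w(x)|^2\le C\int_{D(x,\rho)}|\omega_w|^2d\nu$. As $c$ is minimizing, it spends time at most $2\rho$ in any disc of radius $\rho$. Hence $\int_c|\omega_w|^2\le C$ by \eqref{bil}. So $|H(\int_c\omega,w)|^2=|\int_c\omega_w|^2\le C\ell$.
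\end{proof}

With the constant of Lemma \ref{path}, put $a_X:=\sqrt{C\diam X}$. Define
\begin{equation}\label{M}
M_X(r):=\sum_{|\lambda|\le r}(g-2\pi|\lambda|^2)\,e^{-\pi|\lambda|^2}.
\end{equation}

\begin{proposition}\label{flux}
If $X$ is $\rho$-thick and $a_X\le r\le\sqrt g$, then
$$
M_X(r)\ \le\ Cg^4\,N_X(r)\,e^{-\pi(r-a_X)^2}.
$$
\end{proposition}

\begin{proof}
Fix $y\in\widehat X$ and a unit tangent vector at $y$, and write $\xi=\xi_y$. Let $T(x)$ be the $1$-form obtained by evaluating $T(x,y)$ on this vector. Consider the meromorphic $1$-form
$$
\psi(x):=H(z(x),\xi)\,T(x),\qquad z(x)=A(x)-A(y),
$$
on $\widehat X$. Let $u$ be a coordinate centered at $y$ in which the chosen vector is $\partial/\partial u$. By Lemma \ref{T}, for $x$ near $y$,
$$
\psi(x+\lambda)=e^{-\pi|\lambda|^2}\bigl(H(\lambda,\xi)+|\xi|^2u+\cdots\bigr)\bigl(1-2\pi H(\xi,\lambda)u+\cdots\bigr)\bigl(u^{-2}+O(1)\bigr)du .
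$$
Therefore
\begin{equation}\label{res}
\operatorname{Res}_{y+\lambda}\psi=\bigl(|\xi|^2-2\pi|H(\xi,\lambda)|^2\bigr)\,e^{-\pi|\lambda|^2}.
\end{equation}

Let $P$ be the image in $\widehat X$ of the Dirichlet polygon of $X$ centered at a lift of $y$ to $\HH$. The translates $P+\lambda$ tile $\widehat X$, and $P+\lambda$ contains the single pole $y+\lambda$. The polygon has at most $12g-6$ sides, each of length at most $2\diam X\le Cg$. Every point of $P$ is joined to $y$ by a segment which is minimizing in $X$. Hence $|z|\le a_X$ on $P$ by Lemma \ref{path}. Moreover, the points of $\partial P$ have distance at least $\rho$ from $y$ in $X$.

Apply the residue theorem to each tile $P+\lambda$ with $|\lambda|\le r$, and add. The integrals over the sides cancel in pairs, except for those sides which are shared with a tile $P+\lambda'$ with $|\lambda'|>r$. On such a side $r-a_X\le|z|\le r+a_X\le2\sqrt g$. So Lemmas \ref{T}(2) and \ref{onsager} give there
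$$
|\psi|\le C\sqrt g\ |\xi|\,e^{-\pi(r-a_X)^2}.
$$
These sides have total length at most $Cg^2N_X(r)$. In view of \eqref{res},
$$
\sum_{|\lambda|\le r}\bigl(|\xi_y|^2-2\pi|H(\xi_y,\lambda)|^2\bigr)e^{-\pi|\lambda|^2}
\le Cg^{5/2}\,|\xi_y|\,N_X(r)\,e^{-\pi(r-a_X)^2}.
$$
Now integrate over $y\in X$. By \eqref{bil} the left side gives $M_X(r)$, while $\int_X|\xi_y|\,d\nu\le Cg$.
\end{proof}

\begin{theorem}\label{lower}
For every $\rho$-thick surface $X$, and every $r$ with $a_X\le r\le\sqrt{g/2\pi}$,
$$
N_X(r)\ \ge\ \frac{1}{Cg^3}\,e^{\pi(r-a_X)^2},\qquad\text{where }\ a_X=\sqrt{C\diam X}.
$$
\end{theorem}

\begin{proof}
All the terms in \eqref{M} are nonnegative in this range, and the term $\lambda=0$ equals $g$. So $M_X(r)\ge g$, and Proposition \ref{flux} applies.
\end{proof}

\begin{remark}
For $\rho$-thick surfaces of diameter $O(\log g)$, Theorem \ref{lower} gives
$$N_X(r)\ge e^{(1-o(1))\pi r^2}\qquad\text{whenever }\ r^2/\log g\to\infty\ \text{ and }\ r^2\le g/2\pi .$$
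So the exponential growth starts at the scale of the theorem of Buser and Sarnak. Theorem \ref{main} will show that the constant $\pi$ cannot be increased.
\end{remark}

\section{The maximum of the theta function}\label{se5}

The points $w\in J$ parametrize the line bundles $L_w$ of degree $g-1$, in such a way that $H^0(X,L_w)\neq0$ exactly for $w\in\Theta$. Each $L_w$ is the tensor product of a theta characteristic with a flat unitary line bundle, so it has a Hermitian metric induced by the hyperbolic one. Let $D_w$ be the chiral Dirac operator of $L_w$, which is a constant multiple of $\overline\partial$. Put $\Delta_w=D_w^*D_w$, and denote its eigenvalues by $\mu_1(w)\le\mu_2(w)\le\cdots$. We use three classical facts.

First, by Quillen's curvature theorem \cite{Qu} (see \cite{AMV} for this formula), the zeta regularized determinant satisfies
\begin{equation}\label{quillen}
\det\Delta_w=c(X)\,\|\theta\|^2(w),
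\end{equation}
where $c(X)>0$ does not depend on $w$.

Secondly, the Selberg trace formula in weight one \cite[Chapter 4]{He}, \cite{BoS} reads
\begin{equation}\label{selberg}
\begin{gathered}
\Tr e^{-t\Delta_w}=I(t)+R_w(t),\qquad I(t)=(g-1)\int_{\mathbb R}r\coth(\pi r)\,e^{-tr^2}dr,\\
R_w(t)=\frac1{\sqrt{4\pi t}}\sum_\gamma\frac{\chi_w(\gamma)\,\ell(\gamma_0)}{2\sinh(\ell(\gamma)/2)}\,e^{-\ell(\gamma)^2/4t}.
\end{gathered}
\end{equation}
Here $\gamma$ runs over the oriented closed geodesics, $\gamma_0$ is the underlying primitive geodesic, and $|\chi_w(\gamma)|=1$.

Thirdly, for $w\notin\Theta$ the integral kernel of $D_w^{-1}$ is, up to an absolute constant, the Szeg\H o kernel
$$
S_w(x,y)=\frac{\theta[w](A(x)-A(y))}{\theta[w](0)\,E(x,y)} ,
$$
and Fay's identity \cite[Corollary 2.19]{Fay} says that
$$
\det\bigl(S_w(x_j,y_l)\bigr)_{j,l=1}^k=\frac{\theta[w](v)}{\theta[w](0)}\cdot
\frac{\prod_{j<l}E(x_j,x_l)E(y_l,y_j)}{\prod_{j,l}E(x_j,y_l)},
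$$
where $v=\sum_j(A(x_j)-A(y_j))$. Let $\Pi(\mathbf x,\mathbf y)$ be the product \eqref{Pi} for the $2k$ points $x_j,y_j$, with sign $+1$ at the $x_j$ and $-1$ at the $y_j$. Take pointwise norms in Fay's identity. Using \eqref{char}, and the equality $Q(\sum\epsilon_ju_j)=-\sum_{j<l}\epsilon_j\epsilon_lQ(u_j-u_l)$, which holds when $\sum\epsilon_j=0$, we obtain
\begin{equation}\label{fay}
\|\theta\|(w)\,\bigl|\det S_w(x_j,y_l)\bigr|=\|\theta\|(w+v)\ \Pi(\mathbf x,\mathbf y).
\end{equation}

\begin{lemma}\label{gas}
If $X$ is $\rho$-thick, then $\int_{X^{2k}}\Pi\le(C(g+k))^{2k}$.
\end{lemma}

\begin{proof}
Rename the points $x_1,\dots,x_n$, with $n=2k$. Define $d_j^-$ and $d_j^+$ like $d_j$, using only the points of smaller, respectively larger, index. Then $d_j=\min\{d_j^-,d_j^+\}\ge d_j^-d_j^+$. By Lemma \ref{onsager}, the Cauchy--Schwarz inequality and symmetry,
$$
\int_{X^n}\Pi\le C^n\int_{X^n}\prod_j(d_j^-)^{-1}.
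$$
Integrate over $x_n,x_{n-1},\dots,x_1$ in this order. The function $1/d(x,\cdot)$ has bounded integral over $D(x,1)$, so each integration contributes a factor at most $\nu(X)+Cn$.
\end{proof}

\begin{proposition}\label{small}
Let $X$ be $\rho$-thick. For $k\ge1$ put $J_k=\{w\in J\setminus\Theta\mid\mu_k(w)\le1\}$. Then
$$
\int_{J_k}\|\theta\|(w)\prod_{j=1}^k\mu_j(w)^{-1/2}\,dw\ \le\ \frac{(Cg)^{2k}}{(k!)^2}\int_J\|\theta\| .
$$
\end{proposition}

\begin{proof}
Take $w\in J_k$. Let $f_1,\dots,f_k$ be orthonormal eigensections of $\Delta_w$ for $\mu_1,\dots,\mu_k$. The sections $f'_j=\mu_j^{-1/2}D_wf_j$ are orthonormal eigensections of $D_wD_w^*$.

Over a disc of radius $\rho$, the bundle $L_w$ with its metric and connection is isomorphic to the spin bundle over a disc in $\HH$. By the interior elliptic estimate, each $f$ in the span of the $f_j$ satisfies $|f(x)|\le C(\|f\|_2+\|\Delta_wf\|_2)\le C\|f\|_2$. Hence $\sum_j|f_j(x)|^2\le C$, and in the same way $\sum_j|f'_j(x)|^2\le C$. Integrating, we get $k\le Cg$. Hadamard's inequality gives
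$$
|\det f_j(x_l)|\le C^k,\qquad|\det f'_j(y_l)|\le C^k .
$$

The matrix $\langle D_w^{-1}f'_l,f_j\rangle$ is diagonal with entries $\mu_j^{-1/2}$. The kernel $S_w$ is integrable, so we may expand the determinant of this matrix by applying twice the integral form of the Cauchy--Binet formula. This gives
\begin{align*}
\prod_{j=1}^k\mu_j^{-1/2}&\le\frac{C^k}{(k!)^2}\int_{X^{2k}}|\det f_j(x_l)|\,|\det S_w(x_j,y_l)|\,|\det f'_j(y_l)|\\
&\le\frac{C^k}{(k!)^2}\int_{X^{2k}}|\det S_w(x_j,y_l)| .
\end{align*}
Multiply by $\|\theta\|(w)$, use \eqref{fay}, and integrate in $w$. The integral of $\|\theta\|(w+v)$ over $J$ does not depend on $v$. So Lemma \ref{gas}, with $k\le Cg$, completes the proof.
\end{proof}

\begin{lemma}\label{local}
Consider a sequence of $\rho$-thick surfaces converging to $\HH$, and fix $t_0\ge1$. There are numbers $\kappa=\kappa(X,t_0)>0$ such that, uniformly in $w\in J\setminus\Theta$,
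$$
\kappa\,e^{-g/\sqrt{t_0}+o(g)}\prod_{\mu_j(w)\le1/t_0}\bigl(t_0\,\mu_j(w)\bigr)^{1/2}\ \le\ \|\theta\|(w)\ \le\ \kappa\,e^{o(g)} .
$$
\end{lemma}

\begin{proof}
For $0<t\le t_0$ and $\ell\ge2\rho$ we have $t^{-3/2}e^{-\ell^2/4t}\le C(t_0)e^{-2\ell}$. By Lemma \ref{geom}(1), for every $L$,
$$
|R_w(t)|/t\le C(t_0)\sum_\gamma e^{-2\ell(\gamma)}\le C(t_0)\bigl(n_X(L)+ge^{-L}\bigr).
$$
So $R_w(t)/t=o(g)$ by Lemma \ref{geom}(2), uniformly in $w$ and in $t\le t_0$.

Split the Mellin transform defining the zeta function of $\Delta_w$ at $t_0$. By \eqref{selberg},
$$
-\log\det\Delta_w=c(g,t_0)+\int_0^{t_0}R_w(t)\frac{dt}t+F(w),\qquad
F(w):=\int_{t_0}^\infty\Tr e^{-t\Delta_w}\frac{dt}t ,
$$
where $c(g,t_0)$ comes from $I(t)$ and is independent of $w$. With \eqref{quillen}, this gives $\|\theta\|(w)=\kappa\exp(-F(w)/2+o(g))$ for a suitable $\kappa$. The upper bound follows, because $F\ge0$.

For the lower bound we use $\int_u^\infty e^{-t}dt/t\le\log^+(1/u)+e^{-u}$, which holds for all $u>0$. It implies that
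$$
F(w)\le\sum_{\mu_j\le1/t_0}\log\frac1{t_0\mu_j}+\Tr e^{-t_0\Delta_w}.
$$
Since $r\coth(\pi r)\le|r|+1/\pi$, we have $I(t_0)\le2g/\sqrt{t_0}$. So the last term is at most $2g/\sqrt{t_0}+o(g)$.
\end{proof}

\begin{theorem}\label{flat}
Along a sequence of $\rho$-thick surfaces converging to $\HH$,
$$
\max_J\|\theta\|\ \le\ e^{o(g)}\int_J\|\theta\| .
$$
\end{theorem}

\begin{proof}
Fix $t_0\ge1$. By the lower bound in Lemma \ref{local}, for every $w\notin\Theta$,
$$
\kappa\,e^{-g/\sqrt{t_0}+o(g)}\le\|\theta\|(w)\Bigl(1+\sum_{k\ge1}\mathbf 1_{J_k}(w)\,t_0^{-k/2}\prod_{j=1}^k\mu_j(w)^{-1/2}\Bigr).
$$
Integrate over $J$ and apply Proposition \ref{small}:
$$
\kappa\,e^{-g/\sqrt{t_0}+o(g)}\le\sum_{k\ge0}\frac{(Cg\,t_0^{-1/4})^{2k}}{(k!)^2}\int_J\|\theta\|\le e^{2Cg\,t_0^{-1/4}}\int_J\|\theta\| .
$$
Together with the upper bound in Lemma \ref{local}, this shows that
$$
\limsup\ \frac1g\log\Bigl(\max_J\|\theta\|\Big/\int_J\|\theta\|\Bigr)\le Ct_0^{-1/4}.
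$$
The constant $C$ does not depend on $t_0$, so we may let $t_0\to\infty$.
\end{proof}

\section{Counting the periods}\label{se6}

Write $\NN(t):=N_X(\sqrt{tg/\pi})$, and recall the function $h$ from \eqref{law}. The first lemma is an estimate for Gaussian sums of the kind used in \cite{Ba}.

\begin{lemma}\label{gauss}
Suppose that $Z_X(1)=e^{o(g)}$ along a sequence with $g\to\infty$. Then $\log\NN(t)\le g\,h(t)+o(g)$ for every $t>0$, and equality holds for $t>1$.
\end{lemma}

\begin{proof}
The function $Z_X$ is decreasing and at least $1$. So \eqref{poisson} gives
\begin{equation}\label{Zs}
t^g\le Z_X(1/t)\le t^ge^{o(g)}\qquad\text{for }t\ge1 .
\end{equation}
The upper bound follows from $\NN(t)\le e^{stg}Z_X(s)$, with $s=\min\{1,1/t\}$.

Now fix $1<t_-<t_0<t_+$. If $\pi|\lambda|^2\ge t_+g$, respectively $\pi|\lambda|^2\le t_-g$, then
$$
e^{-\pi|\lambda|^2/t_0}\le e^{(1-x_\pm)g}\,e^{-\pi|\lambda|^2/t_\pm},\qquad x_\pm=t_\pm/t_0 .
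$$
By \eqref{Zs}, such vectors contribute at most $t_0^g\exp(g(1-x_\pm+\log x_\pm)+o(g))$ to $Z_X(1/t_0)$. This is $o(t_0^g)$. Hence, for large $g$, the vectors with $t_-g<\pi|\lambda|^2<t_+g$ contribute at least $t_0^g/2$, and $\NN(t_+)\ge\frac12t_0^g\,e^{gt_-/t_0}$. Let $t_-$ and $t_0$ tend to $t_+$.
\end{proof}

\begin{lemma}\label{converse}
For all $c,L>0$ there is $c'=c'(c,L,\rho)>0$ such that $\log Z_X(1)\ge c'g$ for every $\rho$-thick surface with $n_X(L)\ge cg$.
\end{lemma}

\begin{proof}
At a point of a closed geodesic of length at most $L$, the shortest geodesic loop is simple and has length at most $L$. As in the proof of Lemma \ref{geom}, it is homotopic to a simple closed geodesic of length at most $L$ which passes within distance $C(L)$ of the point. By Lemma \ref{geom}(1), each simple closed geodesic arises in this way at most $C(L)$ times, and it meets at most $C(L)$ others of length at most $L$. So we can select $m\ge c_1g$ disjoint simple closed geodesics of length at most $L$, with $c_1=c_1(c,L,\rho)>0$.

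We claim that there are $k\ge m/4$ disjoint simple closed geodesics which are independent in homology and have length at most $L'=L'(c,L,\rho)$. The rank of the span of a multicurve in homology is the first Betti number of its dual graph. If this rank is less than $m/4$ for our $m$ curves, their complement has more than $3m/4$ components. At most $m/8$ of the components have $|\chi|>16/c_1$. The others have bounded topology and bounded boundary length. By Bers' theorem for surfaces with geodesic boundary (\cite[Chapter 5]{Bu}, \cite{Pa}), they can be cut into pairs of pants along geodesics of bounded length. The new dual graph has $v_1\ge5m/8$ trivalent vertices and $v_2\le m/8$ further vertices, each of valence at least one. Its first Betti number is at least $(3v_1+v_2)/2-v_1-v_2\ge m/4$. This proves the claim.

By the collar theorem \cite[Chapter 4]{Bu}, the $k$ geodesics have disjoint collars whose moduli are bounded below in terms of $L'$. So their classes are dual to closed forms with disjoint supports and energy at most $C(L')$. A sum of $j$ distinct classes among them therefore has $|\lambda|^2\le jC(L')$. Summing over all subsets, we get $Z_X(1)\ge(1+e^{-\pi C(L')})^k$.
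\end{proof}

\begin{theorem}\label{main}
For a sequence of $\rho$-thick surfaces with $g\to\infty$, the following are equivalent:
\begin{enumerate}
\item the sequence converges to $\HH$;
\item for every $t>0$,
$$\log N_X\bigl(\sqrt{tg/\pi}\bigr)=\begin{cases}tg+o(g)&\text{if }t\le1,\\ (1+\log t)\,g+o(g)&\text{if }t\ge1;\end{cases}$$
\item $Z_X(1)=e^{o(g)}$;
\item $\max_J\|\theta\|\le e^{o(g)}\int_J\|\theta\|$.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{flat} says that (1) implies (4). By Lemma \ref{parseval} and the Cauchy--Schwarz inequality, $Z_X(1)\le(\max\|\theta\|/\int_J\|\theta\|)^2$, so (4) implies (3). By Lemmas \ref{geom}(2) and \ref{converse}, (3) implies (1).

Assume (2). By \eqref{poisson} we have $\sum p_\lambda\pi|\lambda|^2=g/2$, so the vectors with $\pi|\lambda|^2\le g$ contribute at least half of $Z_X(1)$. Hence, for every integer $m\geq 1$,
$$
Z_X(1)\le2\sum_{j=1}^m\NN(j/m)\,e^{-(j-1)g/m}\le e^{g/m+o(g)} .
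$$
Thus (2) implies (3).

It remains to deduce (2) from (1) and (3). In view of Lemma \ref{gauss}, only the lower bound for $0<t\le1$ is missing. Put $r=\sqrt{tg/\pi}$. We claim that
\begin{equation}\label{Mlow}
M_X(r)\ge e^{-o(g)} .
\end{equation}
If $t\le1/2$, then $M_X(r)\ge g$. If $1/2<t\le1$, then \eqref{poisson} gives
$$
M_X(r)=\sum_{|\lambda|>r}(2\pi|\lambda|^2-g)\,e^{-\pi|\lambda|^2},
$$
and all these terms are positive. Take $t_1>1$, and keep only the terms with $g<\pi|\lambda|^2\le t_1g$. By Lemma \ref{gauss},
$$
M_X(r)\ge\bigl(\NN(t_1)-\NN(1)\bigr)e^{-t_1g}=\exp\bigl(g(1+\log t_1-t_1)+o(g)\bigr).
$$
Letting $t_1\to1$ proves \eqref{Mlow}.

By Lemma \ref{geom}(2), $a_X=o(\sqrt g)$. So Proposition \ref{flux} applies for large $g$, and with \eqref{Mlow} it gives $\NN(t)\ge e^{\pi r^2-o(g)}=e^{tg-o(g)}$.
\end{proof}

\begin{remark}
Condition (1) holds whenever the systole tends to infinity. Examples are the towers of Galois covers of a fixed surface given by subgroups with trivial intersection, and the principal congruence covers of a compact arithmetic surface studied in \cite{BS}.
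\end{remark}

\begin{corollary}\label{random}
Let $X$ be distributed according to the Weil--Petersson probability measure on $M_g$. For every $t>0$, the quantity $g^{-1}\log N_X(\sqrt{tg/\pi})$ converges in probability to $h(t)$.
\end{corollary}

\begin{proof}
By \cite{MP}, the number of primitive closed geodesics of length at most $L$ converges in law to a Poisson variable with mean $\int_0^L(\cosh\ell-1)\,d\ell/\ell$. So, given $\delta>0$, there are $\rho>0$ and $L_g\to\infty$ with the following property: for large $g$, with probability greater than $1-\delta$, the surface is $\rho$-thick and $n_X(L_g)\le\sqrt g$. Suppose that a fixed deviation from $h(t)$ had probability at least $\delta$ for infinitely many $g$. Then it would occur along a sequence of surfaces with these two properties. Such a sequence converges to $\HH$, which contradicts Theorem \ref{main}.
\end{proof}

\section{Comparison of the projective structures}\label{se7}

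A symmetric bidifferential of biresidue $1$ determines a projective structure through its restriction to $3\Delta$; see \cite[Section 6]{BGV}. The structures $\beta^\theta_X$ and $\beta^\eta_X$ come from $\sigma_X$ and $\eta_X$. The Fuchsian structure $\beta^u_X$ comes from the local expression $du\,dv/(u-v)^2$ in the coordinate of the Poincar\'e disc. We normalize the difference of two projective structures to be the restriction to $\Delta$ of the difference of the bidifferentials. It is a holomorphic quadratic differential $q$, and we write $\|q\|_1=\int_X|q|\,d\nu$. Proposition \ref{poincare} says that
\begin{equation}\label{diff}
\beta^\theta_X-\beta^\eta_X=2\pi^2q_X .
\end{equation}

\begin{proposition}\label{deform}
For every $X$ and $0<\eps<1$ there is a surface $X_\eps$, related to $X$ by a $\frac{1+\eps}{1-\eps}$-quasiconformal homeomorphism, such that
$$
2\pi\|q_X\|_1\le\eps g+\eps^{-1}\log Z_{X_\eps}(1).
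$$
\end{proposition}

\begin{proof}
We may assume that $q_X\ne0$. Let $X_\eps$ be the complex structure defined by the Beltrami differential $\mu=-\eps\,\overline{q_X}/|q_X|$, and let $|\lambda|_\eps$ be its Hodge norm. A real form $f\,du+\overline f\,d\overline u$ has energy
$$
\frac4{1-\eps^2}\int\bigl((1+\eps^2)|f|^2-2\Re(\mu f^2)\bigr)\,\tfrac i2\,du\wedge d\overline u
$$
on $X_\eps$. Apply this to $\Im\omega_\lambda$, which is dual to $\pm\lambda$:
$$
(1-\eps^2)\,|\lambda|_\eps^2\le(1+\eps^2)\,|\lambda|^2+2\Re\int_X\mu\,\omega_\lambda^2 .
$$
Now average with the weights $p_\lambda$. Since $\sum p_\lambda|\lambda|^2=g/2\pi$ and $\int_X\mu q_X=-\eps\|q_X\|_1$, Jensen's inequality gives
$$
\log\frac{Z_{X_\eps}(1)}{Z_X(1)}\ge\pi\sum_\lambda p_\lambda\bigl(|\lambda|^2-|\lambda|^2_\eps\bigr)\ge\frac{2\pi\eps\|q_X\|_1-\eps^2g}{1-\eps^2}.
$$
As both $Z_X(1)$ and $Z_{X_\eps}(1)$ are at least $1$, the proposition follows.
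\end{proof}

The next estimate uses the area method of Bergman and Schiffer \cite{BeS}. It is a counterpart, for $\eta_X$, of the known convergence of the canonical area form to the hyperbolic one (see \cite{BSW}).

\begin{proposition}\label{area}
For every $X$,
$$
16\int_X|\beta^\eta_X-\beta^u_X|^2d\nu\ \le\ \int_X\bigl(\coth^4(\inj/2)-1\bigr)\,d\nu .
$$
\end{proposition}

\begin{proof}
Fix $y\in X$, and let $u$ be the coordinate of the Poincar\'e disc centered at $y$. It is injective on $\{|u|<r\}$ for $r<\tanh(\inj(y)/2)$. Let $\xi$ and $\eta_y$ be obtained by evaluating $\omega$ and $\eta_X(\cdot,y)$ on $\partial/\partial u$ at $y$. Then $|\xi|=2|\xi_y|$, and $\eta_y=(u^{-2}+a+O(u))\,du$, where $|a|=4|\beta^\eta_X-\beta^u_X|(y)$.

By \eqref{eta}, the $a$-periods and $b$-periods of $\eta_y$ are $-\pi Y^{-1}\xi$ and $-\pi\overline\tau Y^{-1}\xi$. These are also the periods of $-\pi\overline{\omega_\xi}$. Hence $\eta_y+\pi\overline{\omega_\xi}=dG$ for a harmonic function $G$ on $X\setminus\{y\}$, and we may take
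$$
G=-\frac1u+au+b\,\overline u+\sum_{n\ge2}(a_nu^n+b_n\overline u^n),\qquad b=\pi|\xi|^2=4\pi|\xi_y|^2 .
$$
Green's formula gives
$$
0\le\frac1{2\pi}\int_{X\setminus\{|u|<r\}}|\nabla G|^2=r^{-2}-(|a|^2+b^2)r^2-\sum_{n\ge2}n(|a_n|^2+|b_n|^2)r^{2n}.
$$
So $|a|^2\le\coth^4(\inj(y)/2)-b^2$. By \eqref{bil}, the mean of $b$ over $X$ is $g/(g-1)$. Therefore the mean of $b^2$ is at least $1$, and the proposition follows by integrating in $y$.
\end{proof}

\begin{theorem}\label{final}
Along a sequence of $\rho$-thick surfaces converging to $\HH$,
$$
\frac{\|\beta^\theta_X-\beta^\eta_X\|_1}{\nu(X)}\longrightarrow0\qquad\text{and}\qquad
\frac{\|\beta^\eta_X-\beta^u_X\|_1}{\nu(X)}\longrightarrow0 .
$$
\end{theorem}

\begin{proof}
Fix $0<\eps<1$ and put $K=(1+\eps)/(1-\eps)$. A $K$-quasiconformal homeomorphism changes the lengths of closed geodesics by a factor at most $K$ \cite{Wo}. So the surfaces $X_\eps$ of Proposition \ref{deform} are $\rho/K$-thick, and $n_{X_\eps}(L)\le n_X(KL)=o(g)$ for every $L$. By Lemma \ref{geom}(2) and Theorem \ref{main}, $\log Z_{X_\eps}(1)=o(g)$. Hence $\limsup 2\pi\|q_X\|_1/g\le\eps$. Since $\eps$ is arbitrary, the first statement follows from \eqref{diff}.

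The function $\coth^4(\inj/2)-1$ is bounded by $C$, and it is small wherever $\inj$ is large. So its integral is $o(g)$. The second statement now follows from Proposition \ref{area} and the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}
By the argument of Corollary \ref{random}, both limits in Theorem \ref{final} hold in probability for Weil--Petersson random surfaces.
\end{remark}

\begin{thebibliography}{BCFP}

\bibitem[AB+]{7s} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault and I. Samet, On the growth of $L^2$-invariants for sequences of lattices in Lie groups, \emph{Ann. of Math.} \textbf{185} (2017), 711--790.

\bibitem[AMV]{AMV} L. Alvarez-Gaum\'e, G. Moore and C. Vafa, Theta functions, modular invariance, and strings, \emph{Comm. Math. Phys.} \textbf{106} (1986), 1--40.

\bibitem[BSW]{BSW} H. Baik, F. Shokrieh and C. Wu, Limits of canonical forms on towers of Riemann surfaces, arXiv:1808.00477.

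\bibitem[BPS]{BPS} F. Balacheff, H. Parlier and S. Sabourau, Short loop decompositions of surfaces and the geometry of Jacobians, \emph{Geom. Funct. Anal.} \textbf{22} (2012), 37--73.

\bibitem[Ba]{Ba} W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, \emph{Math. Ann.} \textbf{296} (1993), 625--635.

\bibitem[BeS]{BeS} S. Bergman and M. Schiffer, Kernel functions and conformal mapping, \emph{Compositio Math.} \textbf{8} (1951), 205--249.

\bibitem[BCFP]{BCFP} I. Biswas, E. Colombo, P. Frediani and G. P. Pirola, A Hodge theoretic projective structure on Riemann surfaces, arXiv:1912.08595.

\bibitem[BGV]{BGV} I. Biswas, A. Ghigi and L. Vai, Theta functions and projective structures, arXiv:2401.16037.

\bibitem[BV]{BV} I. Biswas and L. Vai, On the projective structures given by theta, arXiv:2504.15866.

\bibitem[BoS]{BoS} J. Bolte and H.-M. Stiepan, The Selberg trace formula for Dirac operators, arXiv:math-ph/0607010.

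\bibitem[Bu]{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Progr. Math. 106, Birkh\"auser, 1992.

\bibitem[BS]{BS} P. Buser and P. Sarnak, On the period matrix of a Riemann surface of large genus, \emph{Invent. Math.} \textbf{117} (1994), 27--56.

\bibitem[CFG]{CFG} E. Colombo, P. Frediani and A. Ghigi, On totally geodesic submanifolds in the Jacobian locus, \emph{Internat. J. Math.} \textbf{26} (2015), 1550005.

\bibitem[DVV]{DVV} R. Dijkgraaf, E. Verlinde and H. Verlinde, $c=1$ conformal field theories on Riemann surfaces, \emph{Comm. Math. Phys.} \textbf{115} (1988), 649--690.

\bibitem[Fay]{Fay} J. D. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[He]{He} D. A. Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\mathbb R)$, Vol. I}, Lecture Notes in Math. 548, Springer, 1976.

\bibitem[JSS]{JSS} J. Jorgenson, L. Smajlovi\'c and P. Spilioti, Asymptotics of the spectral determinant of the weighted Laplacian for a sequence of compact Riemann surfaces of infinitely growing volume, arXiv:2607.26779.

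\bibitem[MP]{MP} M. Mirzakhani and B. Petri, Lengths of closed geodesics on random surfaces of large genus, \emph{Comment. Math. Helv.} \textbf{94} (2019), 869--889.

\bibitem[MS]{MS} L. Monk and R. Stan, Spectral convergence of the Dirac operator on typical hyperbolic surfaces of high genus, arXiv:2307.01074.

\bibitem[Mu]{Mu} B. Muetzel, On the second successive minimum of the Jacobian of a Riemann surface, arXiv:1008.2233.

\bibitem[Na]{Na} F. Naud, Determinants of Laplacians on random hyperbolic surfaces, \emph{J. Anal. Math.} \textbf{151} (2023).

\bibitem[On]{On} L. Onsager, Electrostatic interaction of molecules, \emph{J. Phys. Chem.} \textbf{43} (1939), 189--196.

\bibitem[Pa]{Pa} H. Parlier, A shorter note on shorter pants, \emph{Canad. Math. Bull.} \textbf{67} (2024).

\bibitem[Qu]{Qu} D. Quillen, Determinants of Cauchy--Riemann operators over a Riemann surface, \emph{Funct. Anal. Appl.} \textbf{19} (1985), 31--34.

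\bibitem[Wo]{Wo} S. Wolpert, The length spectra as moduli for compact Riemann surfaces, \emph{Ann. of Math.} \textbf{109} (1979), 323--351.

\end{thebibliography}

\end{document}
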